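\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Af}{\mathbb A_{\mathrm{fin}}}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\title{The hyperbolic prime number theorem in asymptotic form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11N45, 11N37; Secondary 11N36, 11J71}

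\begin{document}
\begin{abstract}
Friedlander and Iwaniec conjectured an asymptotic formula for the number of matrices in $\SL(\Z)$ for which $a^2+b^2+c^2+d^2$ is a prime below $x$. From the Elliott--Halberstam conjecture they obtained its order of magnitude. We show that the Elliott--Halberstam conjecture implies the asymptotic formula itself. We prove the same, together with joint equidistribution of angles, for every congruence Fuchsian group over $\Q$ and every pair of CM points or closed geodesics. For size functions of Titchmarsh type the result is unconditional. The new ingredient is an unconditional bound for the contribution of the divisors within a factor $x^{\e}$ of the square root.
\end{abstract}
\maketitle

\section{Introduction}

Let $\G$ be a cofinite Fuchsian group. Spectral theory counts the points of a $\G$-orbit in a large disc and shows that their directions become uniformly distributed \cite{Good}. When $\G$ is arithmetic, the distance can often be measured by an integer $\nu(\g)$. One may then ask whether both statements survive when $\nu(\g)$ is required to be prime.

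The answer depends on the distribution of primes in arithmetic progressions. Following \cite{FI}, we say that $A(\theta)$ holds if, for all $A,\e>0$,
\[
\sum_{q\le x^{\theta-\e}}\ \max_{(a,q)=1}\ \max_{2\le y\le x}\Big|\pi(y;q,a)-\frac{\li(y)}{\varphi(q)}\Big|\ll_{A,\e}\frac{x}{\log^Ax},
\qquad \li(y)=\int_2^y\frac{dt}{\log t}.
\]
The Bombieri--Vinogradov theorem gives $A(1/2)$, and Elliott and Halberstam conjectured $A(1)$. Write $r_2(n)$ for the number of representations of $n$ as a sum of two squares.

\begin{example}[One shift of a prime]
The sum $\sum_{p\le x}r_2(p-1)$ was evaluated by Hooley \cite{Hooley} under GRH and by Linnik \cite{Linnik} unconditionally. Writing $r_2$ as a divisor sum leads to moduli up to $x^{1/2}$. This exceeds the Bombieri--Vinogradov range by a power of $\log x$, and Hooley showed that divisors so close to the square root are negligible.
\end{example}

\begin{example}[Two shifts of a prime]
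The sum $\sum_{p\le x}r_2(p-2)r_2(p+2)$ leads to moduli up to $x$. Even $A(1)$ stops at $x^{1-\e}$, and its extension to $x/\log^Bx$ is false \cite{FG}. The missing moduli now fill a range of positive logarithmic length, for which Hooley's estimate is too weak.
\end{example}

\subsection{Main results}
We show that the missing range in the second example contributes only $O(\e^{1/12})$ times the main term. This is Theorem \ref{thm:approx}, and it is unconditional. It has the following consequences. The letters $p$ and $\ell$ always denote primes.

\subsubsection{The elliptic case}
For $\g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(\Z)$ we have $2\cosh d(i,\g i)=a^2+b^2+c^2+d^2$. Let $\pi_E(x)$ be the number of $\g$ for which this is a prime $p\le x$. Friedlander and Iwaniec \cite{FI} proved that $\pi_E(x)\asymp x/\log x$ if $A(\theta)$ holds for some $\theta$ close enough to $1$, and they conjectured an asymptotic formula. Let $\chi_4$ be the nonprincipal character modulo $4$, and put
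\[
C_E=8\prod_{\ell>2}\Big(1+\frac{2\chi_4(\ell)}{(\ell-1)(\ell+\chi_4(\ell))}\Big).
\]

\begin{thm}\label{thm:ell}
There is an absolute constant $C$ such that, for $1/2\le\theta\le1$, the assumption $A(\theta)$ implies
\[
\limsup_{x\to\infty}\Big|\frac{\pi_E(x)}{\li(x)}-C_E\Big|\le C(1-\theta)^{1/12}.
\]
In particular, the Elliott--Halberstam conjecture implies $\pi_E(x)\sim C_E\li(x)$.
\end{thm}

\subsubsection{The hyperbolic case}
Petridis and Risager \cite{PR} also considered the cocompact group
\[
\G(2,5)=\Big\{\begin{pmatrix}z_1&\sqrt5\,z_2\\ \sqrt5\,z_2'&z_1'\end{pmatrix}\in\SL(\R):z_1,z_2\in\Z[\sqrt2]\Big\},
\]
where $z'$ is the conjugate of $z$. Let $H$ be its subgroup of positive diagonal matrices and $\mathcal I$ the imaginary axis. If $\g$ has positive entries, then $\cosh d(\mathcal I,\g\mathcal I)=ad+bc$ is an integer. Let $\pi_H(x)$ count the double cosets $H\g H$ with positive entries for which it is a prime $p\le x$. Let $\chi_8$ be the character of $\Q(\sqrt2)$.

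\begin{thm}\label{thm:hyp}
Assume $A(1)$. Then
\[
\pi_H(x)\sim\frac{5\log^2(1+\sqrt2)}{2\pi^2}\prod_{\ell\ne2,5}\Big(1+\frac{2\chi_8(\ell)}{(\ell-1)(\ell+\chi_8(\ell))}\Big)\li(x).
\]
The two feet of the corresponding common perpendiculars are jointly equidistributed on $H\backslash\mathcal I$.
\end{thm}

\subsubsection{The general case}\label{sec:setting}
Let $B\subset M_2(\R)$ be an indefinite quaternion algebra over $\Q$, possibly $M_2(\Q)$, and let $\mathcal O$ be an order in $B$. Let $\G\subset\mathcal O\cap\SL(\R)$ be a congruence group, that is, a group containing $(1+N\mathcal O)\cap\SL(\R)$ for some $N$. For $i=1,2$ let $\xi_i\in B$ have trace zero, with $\xi_i^2=D_i$ not a rational square. Then $\xi_i$ determines a CM point or the axis of a closed geodesic, which we call $Z_i$. Put
\[
\G_i=\G\cap\Q(\xi_i),\qquad t(\g)=\tfrac12\tr(\xi_1\g\xi_2\g^{-1}).
\]
When it is large, $|t(\g)|/\sqrt{|D_1D_2|}$ equals $\cosh d(Z_1,\g Z_2)$ if the $Z_i$ are of the same kind, and $\sinh d(Z_1,\g Z_2)$ otherwise.

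A \emph{size function} is a function $\nu=\alpha t+\beta$, with $\alpha\in\Q^\times$ and $\beta\in\Q$, which is integer valued on $\G$. It is \emph{unobstructed} if it takes arbitrarily large positive values coprime to any given integer. This is clearly necessary for it to represent infinitely many primes. It is of \emph{Titchmarsh type} if $\beta^2=\alpha^2D_1D_2$. The functions $a^2+b^2+c^2+d^2+2$ on $\SL(\Z)$ and $bc/5$ on $\G(2,5)$, studied in \cite{FI,PR}, are of this type. Those in Theorems \ref{thm:ell} and \ref{thm:hyp} are not.

Let $\mathcal C_i$ be the set of unit vectors normal to $Z_i$, modulo $\G_i$. It is one circle for a point and two circles for a geodesic. The directions of the shortest segment between $Z_1$ and $\g Z_2$ at its two ends give the \emph{angles} $w(\g)\in\mathcal C_1\times\mathcal C_2$. As $g$ runs over the elements of $\SL(\R)$ with $\nu(g)$ large and positive, $w(g)$ fills a union $\mathcal T$ of one or two tori. We give $\mathcal T$ its uniform probability measure.

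\begin{thm}\label{thm:gen}
Let $\nu$ be an unobstructed size function. If $\nu$ is not of Titchmarsh type, assume $A(1)$. Then, with the constant $C_\nu>0$ in \eqref{eq:Cnu}, every continuous function $\phi$ on $\mathcal T$ satisfies
\[
\sum_{\substack{\g\in\G_1\backslash\G/\G_2\\ \nu(\g)=p\le x}}\phi(w(\g))=\Big(C_\nu\int_{\mathcal T}\phi+o(1)\Big)\li(x).
\]
\end{thm}

Finitely many small $p$, for which $w(\g)$ need not be a point of $\mathcal T$, are omitted from the sum.

\begin{rem}
We do not remove the hypothesis from Theorem \ref{thm:ell}, and it remains open whether $\pi_E(x)\to\infty$. Unconditionally, Sedunova \cite{Sed} found $\gg x/\log x$ matrices for which $a^2+b^2+c^2+d^2\le x$ has at most seven prime factors. Bourgain and Kontorovich \cite{BK} settled the analogue for $\SL(\Z[i])$. The recent asymptotic formula of Jiang, Lau and L\"u \cite{JLL} for primes $u^2+v^2+1$ concerns a single shift.
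\end{rem}

\begin{rem}
Equidistribution over primes in the situation of Theorem \ref{thm:ell} is due to Petridis and Risager \cite{PR}, who deduced it from the lower bound in \cite{FI}. Lemma \ref{lem:nontrivial} follows their method, which builds on \cite{EH,CKLW}. In their two examples of Titchmarsh type they apply the Nair--Tenenbaum bound with $p$ itself as one of the arguments. That bound requires a nonzero constant term, so the frequencies which oscillate only at $p$ need another argument. Lemma \ref{lem:titch} supplies one.
\end{rem}

\begin{rem}
The starting point is Hooley's \cite{Hooley}: the signed sum over the divisors near the square root is rarely nonzero, and it has a small mean square. Localised sums of this kind were studied further in \cite{BT}. Here the saving is only a constant, so no factor growing with $x$ may be lost. We use a smooth cutoff and apply Cauchy's inequality with weights chosen to lose nothing at the primes below $x^\e$. The divisors made of very large primes are counted with a sieve, which for irreducible polynomials is carried out on $\SL(\Z)$.

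Section \ref{sec:tools} lists the bounds we quote. Section \ref{sec:div} contains the main estimate and evaluates the divisor sums over primes. Section \ref{sec:gen} reduces Theorem \ref{thm:gen} to these sums, and Section \ref{sec:ex} computes the two constants.
\end{rem}

\section{Bounds for multiplicative functions and sifted sets}\label{sec:tools}

Let $f\in\Z[X]$ be primitive of degree $1$ or $2$, with positive leading coefficient, no repeated root, and $f(0)\ne0$. Let $\kappa$ be the number of its irreducible factors. Write $f=f_1f_2$, where $f_2=1$ if $\kappa=1$, and $f_1,f_2$ are linear with positive leading coefficients if $\kappa=2$. Let $\rho_i(d)$ be the number of roots of $f_i$ modulo $d$.

The first bound is due to Nair and Tenenbaum \cite[Theorem 3]{NT}. See \cite{Hen} for a version allowing fixed prime divisors.

\begin{thm}\label{thm:NT}
There is an absolute $\eta_0>0$ with the following property. Let $g_1,g_2\ge0$ be multiplicative, with $g_i(\ell^k)\le A^k$ and $g_i(n)\le An^{\eta_0}$. Then, for large $x$,
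\[
\sum_{x<p\le2x}g_1(f_1(p))g_2(f_2(p))\ll_{f,A}\frac{x}{\log x}\exp\Big(\sum_{i=1,2}\sum_{\ell\le x}\frac{\rho_i(\ell)(g_i(\ell)-1)}{\ell}\Big).
\]
\end{thm}

We use the upper bound sieve in the following form \cite[Chapter 6]{IK}.

\begin{thm}\label{thm:brun}
Let $\mathcal A$ be a finite set with subsets $\mathcal A_\ell$, indexed by some of the primes $\ell\le Z$. For squarefree products $q$ of these primes write $\#\bigcap_{\ell\mid q}\mathcal A_\ell=X\prod_{\ell\mid q}g(\ell)+R_q$, where $0\le g(\ell)\le\min(1/2,A/\ell)$. Then the number of elements in no $\mathcal A_\ell$ is
\[
\ll_AX\prod_\ell(1-g(\ell))+\sum_{q\le Z}|R_q|.
\]
\end{thm}

The next result rests on Selberg's uniform spectral gap; see \cite[Section 3]{NS}. Here $\|\g\|^2=a^2+b^2+c^2+d^2$.

\begin{thm}\label{thm:lattice}
There is an absolute $\eta\in(0,1/5)$ such that, uniformly in $q\ge 1$ and $\g_0\in\SL(\Z/q\Z)$,
\[
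\#\{\g\in\SL(\Z):\|\g\|^2\le X,\ \g\equiv\g_0\bmod q\}=\frac{6X}{\#\SL(\Z/q\Z)}+O(X^{1-\eta}).
\]
\end{thm}

Finally, Landreau \cite{Lan} proved that the divisor function satisfies
\begin{equation}\label{eq:landreau}
\tau(n)\ll\sum_{e\mid n,\ e\le n^{1/10}}\tau(e)^{10}.
\end{equation}

\section{Divisor sums over primes}\label{sec:div}

\subsection{A truncated divisor sum}
Let $f$ be as in Section \ref{sec:tools}, and let $\chi_1$ be the character of a quadratic field. If $f$ is an irreducible quadratic, of discriminant $\mathfrak d$, we assume that $\chi_2=\chi_1\left(\frac{\mathfrak d}{\cdot}\right)$ is nonprincipal.

Let $\Sigma$ be a finite set of primes. We require it to contain $2$ and every prime dividing $f(0)$, the leading coefficient of $f$, the discriminant of $f$ or the conductor of $\chi_1$. Let $\chi$ be the character which vanishes on $\Sigma$ and agrees with $\chi_1$ at the other primes. Put
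\[
r(n,t)=\sum_{d\mid n}\chi(d)d^{it},\qquad r(n)=r(n,0)\ge0.
\]
For $i\le\kappa$ and $\ell\notin\Sigma$, the product $\rho_i(\ell)\chi(\ell)$ equals $\chi_1(\ell)$ if $f_i$ is linear and $\chi_1(\ell)+\chi_2(\ell)$ if $f_i$ is quadratic. Hence, uniformly for $y\ge2$ and $|t|\le1$,
\begin{equation}\label{eq:mertens}
\sum_{\ell\le y}\frac{\rho_i(\ell)}{\ell}=\log\log y+O(1),\qquad\sum_{\ell\le y}\frac{\rho_i(\ell)\chi(\ell)}{\ell^{1+it}}=O(1).
\end{equation}

Write $f_i(n)=M_im_i$, where $M_i$ is composed of primes in $\Sigma$ and $m_i$ is free of them. Then $(m_1,m_2)=1$ and $r(f(n))=r(m_1)r(m_2)$. Let $W$ have $\Sigma$ as its set of prime factors. We call a reduced class modulo $W$ \emph{admissible} if, for the large $n$ in it, $M_1$ and $M_2$ are constant and $\chi(m_1)=\chi(m_2)=1$. Fix such a class, and let $\cP$ be the set of its primes in $(x,2x]$.

Fix a smooth nonincreasing function $\Phi$ with $\Phi(u)+\Phi(-u)=1$ and $\Phi(u)=0$ for $u\ge1$. Put $z=x^\e$, $Y=\sqrt{f_1(x)}$ and
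\[
r^\sharp(m)=2\sum_{d\mid m}\chi(d)\,\Phi\Big(\frac{\log(d/Y)}{\log z}+2\Big).
\]
Only divisors $d\le Yx^{-\e}$ occur in $r^\sharp$. From now on $\e$ is small, and $x$ is large in terms of $\e$. Implied constants may depend on $f,\chi,W,\Phi$, but not on $\e$.

\begin{thm}\label{thm:approx}
We have
\[
\sum_{p\in\cP}|r(m_1)-r^\sharp(m_1)|\,r(m_2)\ll\e^{1/12}\frac{x}{\log x}.
\]
\end{thm}

The proof takes up the next three subsections. Put $h=\Phi'$ and
\begin{equation}\label{eq:Delta}
\Delta(m,u)=\sum_{d\mid m}\chi(d)\,h\Big(\frac{\log d}{\log z}-u\Big)=\frac1{2\pi}\int_\R\hat h(s)\,r\Big(m,\frac{s}{\log z}\Big)e^{-isu}\,ds.
\end{equation}
Since $\chi(m_1)=1$, pairing $d$ with $m_1/d$ gives
\[
r(m_1)=2\sum_{d\mid m_1}\chi(d)\,\Phi\Big(\frac{\log(d/\sqrt{m_1})}{\log z}\Big).
\]
As $\sqrt{m_1}\asymp Y$, the fundamental theorem of calculus yields
\begin{equation}\label{eq:diff}
|r(m_1)-r^\sharp(m_1)|\le2\int_{|u-u_0|\le2}|\Delta(m_1,u)|\,du,\qquad u_0=\frac{\log Y}{\log z}.
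\end{equation}

\subsection{A mean value}
Write $\rho^*(c)=\rho_1(c)(c/\varphi(c))^{A}$, where $A$ is a sufficiently large constant. The variable $c$ is always free of primes in $\Sigma$.

\begin{lem}\label{lem:mean}
We have
\[
\sum_{c\le x}\frac{\rho^*(c)}{c}\int_\R|\Delta(c,u)|\,du\ll\e^{1/2-\sqrt2}\log x.
\]
\end{lem}

\begin{proof}
The function $\Delta(c,\cdot)$ is supported in $[-1,1+1/\e]$. By Cauchy's inequality, Plancherel's formula and the rapid decay of $\hat h$,
\[
\int_\R|\Delta(c,u)|\,du\ll\e^{-1/2}\sum_{S=1,2,4,\dots}\frac{I_S(c)^{1/2}}{S^{10}},\qquad I_S(c)=\int_{-S}^S\Big|r\Big(c,\frac s{\log z}\Big)\Big|^2ds.
\]
We have $I_S(c)\le2S\tau(c)^2$ and $\sum_{c\le x}\rho^*(c)\tau(c)/c\ll\log^2x$. So the terms with $S>\log z$ contribute $o(1)$ as $x\to\infty$.

Let $S\le\log z$ and $y=z^{1/S}$. Define a positive multiplicative function $g$ by $g(\ell^k)=1$ for $k\ge2$ and
\[
g(\ell)=\begin{cases}2,&\ell\le y,\ \chi(\ell)=1,\\ \log\ell/\log y,&\ell\le y,\ \chi(\ell)=-1,\\ \sqrt2,&\ell>y.\end{cases}
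\]
In $I_S$ the frequency $t=s/\log z$ satisfies $|t|\le1/\log y\le1$. For $\ell\le y$ we therefore have
\[
|r(\ell,t)|\le g(\ell)\le1+\chi(\ell)+\frac{\log\ell}{\log y}.
\]
For $\ell>y$ we have $|r(\ell,t)|^2/g(\ell)=\sqrt2\,(1+\chi(\ell)\cos(t\log\ell))$. Bounding sums by Euler products and using \eqref{eq:mertens}, we see that both
\[
\sum_{c\le x}\frac{\rho^*(c)g(c)}{c}\qquad\text{and}\qquad\sum_{c\le x}\frac{\rho^*(c)|r(c,t)|^2}{c\,g(c)}
\]
are $\ll(\log y)(\log x/\log y)^{\sqrt2}=(S/\e)^{\sqrt2-1}\log x$. Cauchy's inequality now gives
\[
\sum_{c\le x}\frac{\rho^*(c)}{c}I_S(c)^{1/2}\ll S^{1/2}(S/\e)^{\sqrt2-1}\log x,
\]
and we sum over $S$.
\end{proof}

\subsection{Divisors made of large primes}
With $\eta$ as in Theorem \ref{thm:lattice}, put
\[
\delta=\eta/20,\qquad V=(\log\e)^2,\qquad Z=x^{1/V}.
\]
Since $\e$ is small, $Z\le x^\delta$ and $z^3\le x^\delta$. We call an integer \emph{rough} if it has no prime factor up to $Z$. Write $m_i=c_im_i'$, where $m_i'$ is rough and $c_i$ has no prime factor above $Z$.

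\begin{lem}\label{lem:sieve}
For $c\le x^\delta$ and $Yx^{-2\delta}\le D\le Yx^\delta$ we have
\[
\sum_{\substack{p\in\cP\\ c_1=c,\ c_2\le x^\delta}}r(m_2)\,\#\{d\mid m_1':D<d\le2D\}\ll V^{O(1)}\frac{\rho^*(c)}{c}\frac{x}{\log^3x}.
\]
\end{lem}

\begin{proof}
In both cases below we sift by the primes $\ell\le Z$ which do not divide $cc_2$ and exceed a large constant.

Suppose first that $f_1$ is linear. We have $r(m_2)\le r(c_2)\tau(m_2')$, and we apply \eqref{eq:landreau} to $m_2'$. Fix $c_2$ and rough integers $d\in(D,2D]$ and $e\ll x^{1/10}$. If $\kappa=1$, then $c_2=e=1$. The conditions $cd\mid f_1(p)$ and $c_2e\mid f_2(p)$ confine $p$ to at most one class modulo $cc_2de\ll x^{2/3}$. For each sifting prime, $p$ avoids the $\kappa+1$ roots of $Xf(X)$. By Theorem \ref{thm:brun} the number of such $p$ is
\[
\ll\frac{x}{cc_2de}\Big(\frac{cc_2}{\varphi(cc_2)}\Big)^{3}(\log Z)^{-\kappa-1}.
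\]
Over rough integers we have $\sum_d1/d\ll1/\log Z$ and $\sum_e\tau(e)^{10}/e\ll V^{O(1)}$. By \eqref{eq:mertens},
\[
\sum_{c_2}\frac{r(c_2)}{c_2}\Big(\frac{c_2}{\varphi(c_2)}\Big)^3\ll(\log Z)^{\kappa-1}.
\]
This gives the bound.

Now let $f=a_2X^2+a_1X+a_0$ be irreducible. We may assume $\rho_1(c)\ne0$. We must count the solutions of $f(p)=M_1cde$ with $d,e$ rough and $D<d\le2D$. Interchanging $d$ and $e$ if $D>x$, we may assume that $x^{1/2}\le D\ll x$. A solution determines, and is determined by, the binary quadratic form
\[
[d,\ 2a_2p+a_1,\ a_2M_1ce],
\]
whose discriminant is $\mathfrak d$.

This form equals $Q\circ\g'$, with $Q$ in a fixed finite set and $\g'\in\SL(\Z)$. As $\mathfrak d$ is not a square, we can multiply $\g'$ by an automorph of $Q$ so that its first column has length $\asymp\sqrt D$. Then $\g'=\g\left(\begin{smallmatrix}1&j\\0&1\end{smallmatrix}\right)$ with $\|\g\|^2\ll D$. The middle coefficient of $Q\circ\g$ is $O(D)$, and it differs from $2a_2p+a_1$ by $2jd$. Hence $j\ll x/D$.

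Fix $Q$ and $j$, and write $[k_1,k_2,k_3]=Q\circ\g\left(\begin{smallmatrix}1&j\\0&1\end{smallmatrix}\right)$. It suffices to count the $\g$ with $\|\g\|^2\ll D$ such that $c\mid k_3$ and no sifting prime divides $k_1k_3(k_2-a_1)$. For $q$ coprime to $2\mathfrak d$, the group $\SL(\Z/q\Z)$ acts transitively on the forms of discriminant $\mathfrak d$ modulo $q$. So the densities can be computed on the quadric $k_2^2-4k_1k_3=\mathfrak d$.

Modulo $\ell^k$ the quadric has $\ell^{2k}(1\pm1/\ell)$ points, and $\rho_1(\ell)\ell^k$ of them have $k_3=0$. The condition $c\mid k_3$ therefore has density at most $\rho_1(c)/\varphi(c)$. A sifting prime removes a proportion $(2\rho_1(\ell)+1)/\ell+O(\ell^{-2})$. By Theorems \ref{thm:brun} and \ref{thm:lattice} and by \eqref{eq:mertens}, the number of $\g$ is
\[
\ll\frac{\rho^*(c)}{c}\frac{D}{\log^3Z}+D^{1-\eta}\sum_{q\le Z}(cq)^3.
\]
The last term is at most $Dx^{-3\delta}$, which is negligible. Summing over $Q$ and $j$ completes the proof.
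\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}
Consider first the primes with $c_1c_2>x^\delta$. For them $1\le e^{-\delta V}(c_1c_2)^{1/\log Z}$. We insert this factor, use \eqref{eq:diff} and \eqref{eq:Delta}, and apply Theorem \ref{thm:NT} to the multiplicative functions
\[
|r(m_1,t)|\,c_1^{1/\log Z}\qquad\text{and}\qquad r(m_2)\,c_2^{1/\log Z},\qquad t=\frac{s}{\log z}.
\]
They satisfy its hypotheses with an absolute $A$. The powers of $c_i$ change the sum over $\ell$ by $O(1)$. Moreover $|r(\ell,t)|\le1+\chi(\ell)+\min(2,|t|\log\ell)$ and
\[
\sum_{\ell\le x}\frac{\rho_1(\ell)\min(2,|t|\log\ell)}{\ell}\le4\log(2+|t|\log x)+O(1).
\]
By \eqref{eq:mertens} these primes contribute
\[
\ll e^{-\delta V}\frac x{\log x}\int_\R|\hat h(s)|\,(2+|s|/\e)^4\,ds\ll\frac{\e x}{\log x}.
\]

For the other primes we write $c=c_1$ and use
\[
\Delta(m_1,u)=\sum_{d\mid m_1'}\chi(d)\,\Delta\Big(c,u-\frac{\log d}{\log z}\Big).
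\]
It follows that the integral in \eqref{eq:diff} is at most
\[
\int_\R|\Delta(c,u)|\cdot\#\{d\mid m_1':Yz^{-u-2}\le d\le Yz^{-u+2}\}\,du.
\]
If $\Delta(c,u)\ne0$, the range for $d$ lies in $[Y/(cz^3),Yz^3]$, and it is covered by $O(\e\log x)$ dyadic intervals. By Lemmas \ref{lem:sieve} and \ref{lem:mean} these primes contribute
\[
\ll\e\log x\cdot V^{O(1)}\frac{x}{\log^3x}\cdot\e^{1/2-\sqrt2}\log x=\e^{3/2-\sqrt2}\,V^{O(1)}\frac x{\log x}.
\]
Since $3/2-\sqrt2=0.0857\ldots>1/12$ and $V=(\log\e)^2$, the theorem follows. \qed

\subsection{Evaluation of the sums}
Define
\[
\mathfrak S=\prod_{\ell\notin\Sigma}\Big(1+\frac{(\rho_1(\ell)+\rho_2(\ell))\,\chi(\ell)\,\ell}{(\ell-1)(\ell-\chi(\ell))}\Big),
\]
with the primes in increasing order. Every factor is positive, and by \eqref{eq:mertens} the product converges to a positive number.

\begin{prop}\label{prop:class}
Assume $A(\theta)$ for some $\theta>\frac12\deg f-\e$. Then
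\[
\sum_{p\in\cP}r(f(p))=\Big(\frac{2^\kappa\mathfrak S}{\varphi(W)}+O(\e^{1/12})\Big)\frac x{\log x}.
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:approx} we may replace $r(m_1)$ by $r^\sharp(m_1)$. If $\kappa=2$, we also write $r(m_2)$ as twice the sum of $\chi(d_2)$ over the divisors $d_2<\sqrt{m_2}$ of $m_2$. This fails only when $m_2$ is a square, at a total cost $O(x^{2/3})$. If $\kappa=1$, put $d_2=1$.

Let $\rho(d_1,d_2)=\rho_1(d_1)\rho_2(d_2)$ if $(d_1,d_2)=1$, and let it be $0$ otherwise. For given $d_1,d_2$ we are counting primes in an interval and in $\rho(d_1,d_2)$ reduced classes modulo $Wd_1d_2\ll x^{\frac12\deg f-\e}$. A modulus $q$ occurs with at most $\tau(q)$ classes, and Cauchy's inequality removes this multiplicity in the usual way. So $A(\theta)$ shows that the sum equals
\[
\frac{2^\kappa}{\varphi(W)}\int_x^{2x}\sum_{d_1,d_2}\frac{\chi(d_1d_2)\rho(d_1,d_2)}{\varphi(d_1d_2)}\prod_{i\le\kappa}\Phi_i(d_i)\,\frac{dy}{\log y}+o\Big(\frac x{\log x}\Big).
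\]
Here $\Phi_1$ is the cutoff in $r^\sharp$, and $\Phi_2$ is the indicator of $d_2^2<f_2(y)/M_2$. Both are nonincreasing and equal to $1$ up to $x^{1/4}$.

Let $b_i=\chi_1$ if $f_i$ is linear, and $b_i=\chi_1*\chi_2$ if $f_i$ is quadratic. Comparing Euler factors shows that $\chi(d_1d_2)\rho(d_1,d_2)d_1d_2/\varphi(d_1d_2)$ is the Dirichlet convolution of $\prod_{i\le\kappa}b_i(d_i)$ with a function $b_0$ satisfying $\sum|b_0(k_1,k_2)|/(k_1k_2)<\infty$. The series $\sum_jb_i(j)/j$ converges. By partial summation, the sums $\sum_jb_i(j)\Phi_i(kj)/j$ are uniformly bounded, and for fixed $k$ they tend to that series. By dominated convergence the sum over $d_1,d_2$ tends, uniformly in $y$, to its Euler product, which is $\mathfrak S$.
\end{proof}

Let $\Z_\Sigma^\times=\prod_{\ell\in\Sigma}\Z_\ell^\times$, with its Haar probability measure. A \emph{local weight} is a locally constant function $v$ on the part of $\Z_\Sigma^\times$ where no coordinate of $f(n)$ vanishes, with two properties. First, $v(n)\ll\tau(M_1M_2)^2$. Second, for large integers $n$, we have $v(n)=0$ unless $\chi(m_1)=\chi(m_2)=1$.

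\begin{cor}\label{cor:weight}
Let $v$ be a local weight.
\begin{enumerate}
\item If $\deg f=1$, or if $A(1)$ holds, then
\[
\sum_{p\le x}v(p)r(f(p))=\Big(2^\kappa\mathfrak S\int_{\Z_\Sigma^\times}v+o(1)\Big)\li(x).
\]
\item Let $\deg f=1$. Let $a(p)$ be bounded, and suppose that for all $A,\e>0$
\begin{equation}\label{eq:BVa}
\sum_{q\le x^{1/2-\e}}\max_{(b,q)=1}\Big|\sum_{\substack{x<p\le2x\\p\equiv b\bmod q}}a(p)\Big|\ll_{A,\e}\frac x{\log^Ax}.
\end{equation}
Then $\sum_{p\le x}v(p)a(p)r(f(p))=o(\li(x))$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{thm:NT} and \eqref{eq:mertens}, $\sum_{p\le x}\tau(M_1)^3\tau(M_2)^3r(f(p))\ll\li(x)$. So the primes with $\tau(M_1M_2)>R$ contribute $O(\li(x)/R)$. The rest of the support of $v$ is a finite union of admissible classes, on each of which $v$ is constant.

For (1) we apply Proposition \ref{prop:class} to each class and sum over dyadic intervals. We then let $\e\to0$ and finally $R\to\infty$, noting that $v$ is integrable. For (2) we argue in the same way, using Theorem \ref{thm:approx} and then \eqref{eq:BVa}.
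\end{proof}

\section{The general case}\label{sec:gen}

\subsection{Parametrisation of $\G$}
We return to the notation of Section \ref{sec:setting}. Put
\[
K_i=\Q(\xi_i),\qquad L=K_1\otimes K_2,\qquad\sigma=\xi_1\otimes\xi_2,\qquad F=\Q[\sigma].
\]
Then $\sigma^2=D_1D_2$ and $L=F\otimes K_1$. Conjugating both factors gives an involution $s\mapsto s^*$ of $L$, whose fixed algebra is $F$. Either $L$ is a field, or $F\cong\Q\times\Q$ and $L\cong K_1\times K_1$.

The algebra $L$ acts faithfully on $B$ by $(s_1\otimes s_2)y=s_1ys_2$, so $B$ is free of rank one over $L$. We fix a generator and identify $B$ with $L$. For this point of view compare \cite{HY}. Let $X_n$ be the variety of $y\in B$ with $\det y=1$ and $\nu(y)=n$.

\begin{lem}\label{lem:param}
There is $\mu\in F^\times$ such that $X_n$ is given by
\[
yy^*=\lambda(n),\qquad\lambda(n)=\mu\,(n-\beta+\alpha\sigma).
\]
\end{lem}

\begin{proof}
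Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form with $\langle y,y\rangle=\det y$. The adjoint of $s\in L$ is $s^*$. Choose $u\in F$ with $\langle c,1\rangle=\Tr_{F/\Q}(uc)$ for all $c\in F$. Then $\langle cy,y\rangle=\Tr(ucyy^*)$, and $u$ is invertible because the form is nondegenerate. If $\det y=1$, then $t(y)=\langle\sigma y,y\rangle$. So the equations $\det y=1$ and $t(y)=t$ together say that $uyy^*=(t+\sigma)/(2\sigma)$. Take $\mu=1/(2\alpha u\sigma)$.
\end{proof}

From now on $n$ is large. Then $X_n$ is a torsor under the torus $T=\{s\in L:ss^*=1\}$. It has real points, because $\nu$ is unbounded above.

Let $G_i$ be the centraliser of $\xi_i$ in $\SL(\R)$. The map $G_1\times G_2\to T(\R)$ has finite kernel, and its image $T'$ has finite index. The image $U$ of $\G_1\times\G_2$ is therefore discrete and cocompact in $T(\R)$. Put $\Lambda=\G+N\mathcal O$, a finite union of cosets of a lattice. Its elements of determinant $1$ are exactly those of $\G$. Hence the double cosets with $\nu=n$ are the orbits of $U$ on $X_n(\Q)\cap\Lambda$.

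Let $f_*$ be the primitive integral positive multiple of $(X-\beta)^2-\alpha^2D_1D_2$. Its irreducible factors correspond to the field factors of $F$, and hence to those of $L$. Put $f=f_*/X$ if $\nu$ is of Titchmarsh type, and $f=f_*$ otherwise. With $\chi_1$ the character of $K_1$, the assumptions of Section \ref{sec:div} hold: when $\chi_2$ is defined, it is induced by the character of $K_2$.

Let $\hat\Lambda$ be the closure of $\Lambda$ in $L\otimes\Af$, where $\Af$ denotes the finite adeles. We take $\Sigma$ so large that, outside $\Sigma$, the elements $\mu,\alpha,\sigma$ are units, $\beta$ is integral, and $\hat\Lambda$ is the product of the maximal orders.

\subsection{The Weyl sums}
Choose $g_n\in X_n(\R)$. For a character $\xi$ of $T(\R)/U$ put
\[
S(\xi,n)=\sum_{\g\in U\backslash(X_n(\Q)\cap\Lambda)}\xi(\g/g_n).
\]
Let $J$ be the stabiliser of $\hat\Lambda$ in $T(\Af)$. It is compact and open, and we give it measure $1$. Only finitely many characters $\psi$ of the compact group $T(\Q)\backslash T(\A)/J$ restrict to $\xi$ on $T(\R)$. For such a $\psi$ and for $y_n\in X_n(\Q)$ put
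\[
I_\psi(n)=\xi(y_n/g_n)\int_{T(\Af)}1_{\hat\Lambda}(sy_n)\,\overline{\psi(s)}\,ds.
\]
This does not depend on $y_n$. If $X_n(\Q)$ is empty, put $I_\psi(n)=0$. The following lemma is Siegel's mass formula for $T$, with characters.

\begin{lem}\label{lem:mass}
There is $c_0>0$, independent of $\xi$ and $n$, such that $S(\xi,n)=c_0\sum_\psi I_\psi(n)$.
\end{lem}

\begin{proof}
We may assume that $y_n$ exists. The function
\[
\Theta(s)=\sum_{s'\in U\backslash T(\Q)}\xi(s's_\infty)\,1_{\hat\Lambda}(s's_{\mathrm{fin}}\,y_n)
\]
is defined on $T(\Q)\backslash T(\A)/J$ and transforms by $\xi$ under $T(\R)$. So it is a linear combination of the $\psi$. By unfolding, the coefficient of $\psi$ is $c_0$ times the integral in $I_\psi(n)$. Here $c_0$ is the volume of $T(\R)/U$ when $T(\Q)\backslash T(\A)$ has volume $1$. Finally, $S(\xi,n)=\xi(y_n/g_n)\Theta(1)$.
\end{proof}

The integral in $I_\psi(n)$ is a product of one factor for $\Sigma$ and one for each $\ell\notin\Sigma$. Transport the Haar measure from $T$ to $X_n$, and let $v(n)$ be the measure of the set of points of $\prod_{\ell\in\Sigma}X_n(\Q_\ell)$ lying in the $\Sigma$-component of $\hat\Lambda$.

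Let $\ell\notin\Sigma$ and $k=\ord_\ell f_*(n)$. If $k=0$, the integral points of $X_n(\Q_\ell)$ form one $J_\ell$-orbit. If $k>0$, then $F\otimes\Q_\ell=\Q_\ell^2$, and $\lambda(n)$ has valuations $k$ and $0$. When $\chi(\ell)=-1$ there is one orbit for even $k$ and none for odd $k$. When $\chi(\ell)=1$ there are $k+1$ orbits, corresponding to the ideals $\mathfrak P^j(\mathfrak P^*)^{k-j}$ for a prime $\mathfrak P$ of $L$ above $\ell$. In every case the number of orbits is $r(\ell^k)$.

\begin{lem}\label{lem:trivial}
We have $I_1(n)=v(n)r(f_*(n))$, and $v$ is a local weight for $f$. If $\nu$ is of Titchmarsh type and $v(p)\ne0$, then $r(p)=2$.
\end{lem}

\begin{proof}
The formula has just been proved when $X_n(\Q)\ne\emptyset$. Otherwise Hasse's norm theorem shows that some $X_n(\Q_\ell)$ is empty, and both sides vanish.

If $n'$ is close to $n$ at the primes of $\Sigma$, then $\lambda(n')/\lambda(n)$ is the square of an element close to $1$ in the completion of $F$. Multiplication by this element shows that $v(n')=v(n)$. In a fixed lattice, $X_n(\Q_\ell)$ meets $O((1+\ord_\ell f_*(n))^2)$ orbits of the maximal compact subgroup of $T(\Q_\ell)$. This gives the required upper bound for $v$.

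If $v(n)\ne0$, then $\lambda(n)$ is a local norm from $L$ above $\Sigma$ and at infinity. We apply Hilbert reciprocity in each field factor of $F$. It shows that $\chi$ equals $1$ on the part prime to $\Sigma$ of the value at $n$ of each irreducible factor of $f_*$. This proves the remaining claims.
\end{proof}

For a character $\psi$ put $\Psi(s)=\psi(s/s^*)$. This is a Hecke character of $L$, unramified outside $\Sigma$ and trivial on the ideles of $F$. By Hilbert's Theorem 90, it is nontrivial if $\psi$ is.

\begin{lem}\label{lem:nontrivial}
Suppose that $\Psi$ is nontrivial on the field factor $L_i$ of $L$ belonging to $f_i$, for some $i\le\kappa$. Then $\sum_{p\le x}|I_\psi(p)|=o(\li(x))$.
\end{lem}

\begin{proof}
Let $g_1,g_2$ be multiplicative and equal to $r$ at all prime powers, with one exception. For the index $i$ in the statement, and for $\ell\notin\Sigma$ split completely in $L_i$, put
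\[
g_i(\ell)=\max_{\mathfrak P\mid\ell}|1+\Psi(\mathfrak P)|\le2=r(\ell),
\]
where $\mathfrak P$ runs over primes of $L_i$. By the description of the orbits,
\[
I_\psi(p)\ll\tau(M_1)^2\tau(M_2)^2g_1(m_1)g_2(m_2).
\]

The Galois conjugates of $\Psi$ on $L_i$ have at most two distinct kernels, since $\Psi(s^*)=\Psi(s)^{-1}$. A group is not the union of two proper subgroups. So there is an idele class at which none of the conjugates equals $1$. By Hecke's equidistribution theorem there is $c>0$ such that $g_i(\ell)\le2-c$ on a set of completely split primes of positive density. Theorem \ref{thm:NT} and \eqref{eq:mertens} now save a positive power of $\log x$.
\end{proof}

This covers every $\psi\ne1$ unless $\nu$ is of Titchmarsh type. In that case write $L=K_1\times K_1$, and let $y^{(0)}$ denote the component of $y$ belonging to the factor $X$ of $f_*$.

\begin{lem}\label{lem:titch}
Let $\nu$ be of Titchmarsh type, and suppose that $\psi\ne1$ depends only on $s^{(0)}$. Suppose that all $g_n$ have the same pair of normal vectors and depend continuously on $n$. Then $\sum_{p\le x}I_\psi(p)=o(\li(x))$.
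\end{lem}

\begin{proof}
The $Z_i$ are of the same kind. So $g_n=(\cosh(d/2)+\sinh(d/2)j)g$, where $d=d(Z_1,g_nZ_2)$, the fixed element $g$ maps $Z_2$ to $Z_1$, and $j$ generates the translations along the common perpendicular. Since $j$ anticommutes with $\xi_1$, the elements $g$ and $jg$ lie in the two eigenspaces of $\sigma$. Hence $g_n^{(0)}$ varies only by positive real factors.

Extend $\psi$ to a unitary Hecke character $\omega$ of $K_1$ which is trivial on $\R_{>0}$. Enlarge $\Sigma$ so that $\omega$ is unramified outside it. As $\omega(y_n^{(0)})=1$, we have
\[
I_\psi(p)=\overline{\omega_\infty(g_p^{(0)})}\int_{X_p(\Af)}1_{\hat\Lambda}(y)\,\overline{\omega(y^{(0)})}\,dy=v_\omega(p)\,a(p)\,r(f(p)).
\]
Here $a(p)=\sum_{N\mathfrak P=p}\overline{\omega(\mathfrak P)}$. The function $v_\omega$ is the factor at $\Sigma$ times the constant in front of the integral. It is a local weight, by the proof of Lemma \ref{lem:trivial}.

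Since $\psi\ne1$, the character $\omega$ does not factor through the norm. So the $a(p)$ are the Hecke eigenvalues of a unitary cuspidal automorphic representation of $\mathrm{GL}_2$ over $\Q$. Jiang, L\"u, Thorner and Wang \cite{JLTW} proved that such eigenvalues satisfy \eqref{eq:BVa}. Corollary \ref{cor:weight}(2) finishes the proof.
\end{proof}

\subsection{Counting and equidistribution over primes}
\begin{proof}[Proof of Theorem \ref{thm:gen}]
By Lemma \ref{lem:trivial} and Corollary \ref{cor:weight}(1), we have $c_0\sum_{p\le x}I_1(p)=(C_\nu+o(1))\li(x)$, where
\begin{equation}\label{eq:Cnu}
C_\nu=2^{\kappa_*}c_0\,\mathfrak S\int_{\Z_\Sigma^\times}v
\end{equation}
and $\kappa_*$ is the number of irreducible factors of $f_*$. The function $\nu$ takes a large value $n$ free of primes in $\Sigma$. Then $v$ is positive near $n$, so $C_\nu>0$.

By Weyl's criterion we may assume that $\phi$ is a character on one torus of $\mathcal T$ and vanishes on the other, if there is one. An element of $X_n(\R)$ is determined up to sign by its two normal vectors. Hence the tori of $\mathcal T$ correspond bijectively to the orbits of $T'$ on $X_n(\R)$. Choose the $g_n$ as in Lemma \ref{lem:titch}, above the origin of the given torus.

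The function $s\mapsto\phi(w(sg_n))$ vanishes outside $T'$. On $T'$ it is a character $\xi_0$ of $T'/U$ which does not depend on $n$. Therefore
\[
\sum_{\substack{\g\in\G_1\backslash\G/\G_2\\ \nu(\g)=n}}\phi(w(\g))=\frac1{[T(\R):T']}\sum_{\xi|_{T'}=\xi_0}S(\xi,n).
\]
We sum over primes and apply Lemma \ref{lem:mass}. By Lemmas \ref{lem:nontrivial} and \ref{lem:titch}, every $\psi\ne1$ contributes $o(\li(x))$. The character $\psi=1$ occurs exactly when $\xi_0=1$. In that case $\int\phi=1/[T(\R):T']$, and otherwise $\int\phi=0$.
\end{proof}

\section{The elliptic and hyperbolic cases}\label{sec:ex}

If $\kappa=2$, then the Euler factors of $\mathfrak S$ can be written as
\begin{equation}\label{eq:euler}
1+\frac{2\chi(\ell)\ell}{(\ell-1)(\ell-\chi(\ell))}=\frac{1-\ell^{-2}}{(1-\chi(\ell)/\ell)^{2}}\,P_\ell,\qquad P_\ell=1+\frac{2\chi(\ell)}{(\ell-1)(\ell+\chi(\ell))}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
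Take $f=X^2-4$, $\chi=\chi_4$ and $\Sigma=\{2\}$. For $\g\in\SL(\Z)$ we have $\|\g\|^2\pm2=(a\pm d)^2+(b\mp c)^2$. It follows, as in \cite{FI}, that the number of $\g$ with $\|\g\|^2=n$ odd is
\[
\tfrac12r_2(n-2)r_2(n+2)=8r(f(n)).
\]
This vanishes unless $n\equiv3\bmod4$, which is an admissible class.

If $\theta<1$ is close to $1$, we apply Proposition \ref{prop:class} with $\e=2(1-\theta)$ and sum over dyadic intervals. For large $x$ this gives
\[
\pi_E(x)=\big(16\,\mathfrak S+O((1-\theta)^{1/12})\big)\li(x).
\]
For $\theta=1$ we let $\e\to0$. For the remaining $\theta$, the bound $\pi_E(x)\ll\li(x)$ from Theorem \ref{thm:NT} suffices. Since $L(1,\chi_4)=\pi/4$, formula \eqref{eq:euler} gives
\[
16\,\mathfrak S=16\cdot\frac{\pi^2}{16}\cdot\frac8{\pi^2}\prod_{\ell>2}P_\ell=C_E.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Take $f_1=X-1$, $f_2=X+1$, $\chi_1=\chi_8$ and $\Sigma=\{2,5\}$. By \cite[Section 4]{PR}, the number of double cosets with positive entries and $bc=5n$ is $2\,(1*\chi_8)(n)\,(1*\chi_8)(5n+1)$. Here $ad+bc=10n+1$. Since $\chi_8(5)=-1$, we obtain $\pi_H(x)=\sum_{p\le x}v(p)r(f(p))$ for the following local weight. We have $v(n)=2$ if $\ord_5(n-1)$ is odd and $\chi_8$ takes the values $-1$ and $1$ on the odd parts of $n-1$ and $n+1$ respectively. Otherwise $v(n)=0$.

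The condition at $5$ has measure $5/24$. For the condition at $2$ put $k=(n-1)/2$. It forces $k\equiv0,3,5$ or $6\bmod8$, and it holds on half of each of these classes. So it has measure $1/4$, and $\int v=5/48$. Since $L(1,\chi_8)=\log(1+\sqrt2)/\sqrt2$, formula \eqref{eq:euler} gives
\[
\mathfrak S=\frac{\log^2(1+\sqrt2)}{2}\cdot\frac{36}{25}\cdot\frac{25}{3\pi^2}\prod_{\ell\ne2,5}P_\ell=\frac{6\log^2(1+\sqrt2)}{\pi^2}\prod_{\ell\ne2,5}P_\ell.
\]
Corollary \ref{cor:weight}(1) now gives the asymptotic formula. The double cosets with positive entries are those lying above one of the two tori of $\mathcal T$, so equidistribution follows from Theorem \ref{thm:gen}.
\end{proof}

\end{document}
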